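\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mult}{{\rm Mult}}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\numberwithin{equation}{section}

\begin{document}
\title[Mirror modules and real Lie supergroups]
{Mirror modules and character formula for real forms of the Lie
superalgebra $\gl_{m|n}$}
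\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The characters of all irreducible Harish-Chandra modules of the real
Lie supergroups $U(p,q|r,s)$, $GL(m|n,\mathbb{R})$ and
$GL(m|n,\mathbb{H})$ are determined, for arbitrary infinitesimal
character and atypicality. They are given by a canonical basis in the
tensor product of two modules over a quantum group of type $A$, which
are built from the Kazhdan-Lusztig-Vogan polynomials of the two
factors of the even subgroup. The proof rests on a super duality for
real groups. It identifies the composition multiplicities of Kac
modules with those of generalized Verma modules over a larger general
linear Lie algebra.
\end{abstract}

\section{Introduction}
The irreducible characters of a real reductive Lie group are computed
by the Kazhdan-Lusztig-Vogan (or simply KLV) polynomials
\cite{LV,Vo}. For the Lie superalgebra $\gl_{m|n}$, the character
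problem was solved for finite dimensional modules by Serganova
\cite{Se} and Brundan \cite{Br}, and for highest weight modules by
Cheng, Lam and Wang \cite{CLW} (see also \cite{BLW}). The solution has
since been carried over to Whittaker modules \cite{Ch} and to finite
$W$-superalgebras \cite{CW}.

Much less is known about real Lie supergroups. Cheng, Lam and Zhang
found the characters of the unitarizable modules of
$\mathfrak{u}(p,q|r,s)$ arising from Howe duality \cite{CLZ}. Kwon
described these characters and their infinite rank analogues by
bitableaux, and proved a determinant formula in infinite rank
\cite{Kw}. All of these are highest weight modules, whereas a general
irreducible Harish-Chandra module has no highest weight for any Borel
subalgebra. Chen and Mazorchuk classified arbitrary simple
$\gl_{m|n}$-modules in terms of the even part, and found the so-called
rough structure of their Kac modules \cite{CM}. This does not determine
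the smaller composition factors, and as far as we know there has been
no counterpart of the KLV algorithm for real Lie supergroups.

In this paper we obtain one for
\begin{equation}\label{forms}
U(p,q|r,s),\qquad GL(m|n,\mathbb{R}),\qquad GL(m|n,\mathbb{H}).
\end{equation}
For $m\neq n$, these account for all real forms of
$\mathfrak{sl}_{m|n}$ \cite{Pa}, and they include the superconformal
groups $U(2,2|N)$. Let $V$ and $W$ be the even and odd parts of the
natural module. The irreducible Harish-Chandra modules $L(X)$ are
parameterized by the irreducible modules $X=X'\boxtimes X''$ of the even
subgroup. The irreducible modules of each factor of this subgroup form
a basis of a module over a quantum group of type $A$, whose structure
constants come from the KLV polynomials. On the tensor product of the
two modules, we let Lusztig's quasi-$R$-matrix act with the Dynkin
diagram reversed in the second factor. This defines a bar involution,
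and hence a canonical element $\sum_Y\ell_{YX}(v)Y$ for each $X$. Our
main result (Theorem \ref{main}) is
\begin{equation}\label{intro}
{\rm ch}\,L(X)={\rm ch}\,\Lambda(V^*\otimes W)
\sum_Y\ell_{YX}(1)\,{\rm ch}\,Y .
\end{equation}
A finite part of the sum suffices to compute the character. When the
even subgroup is compact, \eqref{intro} is Brundan's formula.

The coefficients in Kwon's branching formula do not depend on the
parity of the letters. This is an instance of the super duality of
Cheng, Wang, Zhang and Lam \cite{CWZ,CL}, which trades odd directions
for even ones. It requires those directions to be of highest weight
type, and so it does not apply to \eqref{forms} in general. We replace
it by the following construction. The degenerate affine Hecke algebra
acts on $X''\otimes W^{\otimes l}$, and a change of the parity of $W$
twists this action by the sign automorphism. We show that, up to any
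given $l$, the twisted action is reproduced by an irreducible module of
a larger real group, which we call a {\it mirror} of $X''$. This turns
the Kac module of $X$ into a generalized Verma module, to which the
geometry of flag varieties applies.

For unitary groups, the mirror is obtained from the functor of Etingof,
Freund and Ma \cite{EFM}, a relative of those in \cite{AS,CT}. For the
other two families we use polynomial interpolation in the rank, an idea
due to Deligne (cf.\cite{De,Et}). The mirror of a module of
$GL(n,\mathbb{R})$ is then a module of a quaternionic group, and
conversely. Our method does not cover the orthosymplectic groups, the
complex groups, or the real forms of $\gl_{n|n}$ with even part
$\gl_n(\C)$.\vskip 3mm

The sections are arranged as follows. Section 2 collects the facts we
need on Harish-Chandra modules, quantum groups and localization. In
Section 3, we define the canonical elements and prove the analogue of
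\eqref{intro} for generalized Verma modules. In Section 4, we construct
the mirrors. In Section 5, we deduce the character formula and give
examples.

\section{Preliminaries}
We work over $\C$. Superspaces are subject to the sign rule, and a
supermodule is not distinguished from its parity shift.

\subsection{Harish-Chandra modules}
Let $V=\C^n$. We call a closed subgroup $K\subset GL(V)$ {\it
spherical} if it has finitely many orbits on the flag variety, and we
denote by $\cC(K)$ the category of $(\gl_n,K)$-modules of finite
length. We call $K$ {\it symmetric} if it is one of
$$GL(V_+)\times GL(V_-),\qquad O(V),\qquad Sp(V),$$
where $V=V_+\oplus V_-$ in the first case. Then $\cC(K)$ is the
category of Harish-Chandra modules of $U(\dim V_+,\dim V_-)$,
$GL(n,\mathbb{R})$ or $GL(n/2,\mathbb{H})$, respectively. The
infinitesimal character of the Verma module of highest weight $\lambda$
is written as the multiset of the numbers $a_j=\lambda_j-j+1$.

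Let $\cH_l$ be the degenerate affine Hecke algebra. It is generated by
the simple transpositions $s_1,\ldots,s_{l-1}$ of the symmetric group
and commuting elements $y_1,\ldots,y_l$, with
$y_{i+1}=s_iy_is_i+s_i$ and $s_iy_j=y_js_i$ for $j\neq i,i+1$. It has
the automorphism
\begin{equation}
\flat : s_i\mapsto -s_i,\qquad y_i\mapsto -y_i,
\end{equation}
and $N^\flat$ denotes the twist of a module $N$ by $\flat$.

Put $TX=X\otimes V$ and $\Omega=\sum e_{ab}\otimes e_{ba}$. Then
$\cH_l$ acts on $T^lX$ and on $X\otimes (V^*)^{\otimes l}$, where $s_i$
permutes the tensor factors and $y_i=\sum_{0\leq j<i}\Omega_{ji}$, the
factor $X$ having index $0$ (cf.\cite{AS}). For a multiset $\nu$ of $l$
complex numbers, let $T_\nu X$ be the summand of $T^lX$ on which the
generalized eigenvalues of $y_1,\ldots,y_l$ form $\nu$. If $X$ is
simple, then the generalized infinitesimal character of $T_\nu X$ is
obtained from that of $X$ by successively replacing $i$ with $i+1$, for
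$i\in\nu$. In particular, it determines $\nu$. On $X\otimes V^*$, the
replacement of $i+1$ with $i$ corresponds to the eigenvalue $-i-n$.

\subsection{Multiplicity spaces}\label{mult}
Let $\cC$ be a linear abelian category with objects of finite length
and finite dimensional morphism spaces. The subquotients of the finite
sums of copies of one object form the module category of a finite
dimensional algebra. Hence, for a simple object $Y$, there is an exact
functor $\Mult_Y$ to vector spaces with $\dim\Mult_Y(M)=[M:Y]$. It is
represented by the projective cover of $Y$, and so it is unique up to
isomorphism on each such subcategory. For simple $X,Y\in\cC(K)$, we
obtain finite dimensional $\cH_l$-modules
\begin{equation}
N_l(X,Y)=\Mult_Y(T^lX),\qquad
N^*_l(X,Y)=\Mult_Y(X\otimes(V^*)^{\otimes l}).
\end{equation}

\subsection{Tensor space}
Let ${\bf U}$ be the quantum group over $\mathbb{Q}(v)$ with generators
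$e_i,f_i,k_i^{\pm1}$ $(i\in\C)$, attached to the graph which joins $i$
to $i+1$. Thus there is one copy of $U_v(\mathfrak{sl}_\infty)$ for
each coset in $\C/\Z$. We use the comultiplication
$$\Delta(e_i)=e_i\otimes k_i+1\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes 1+k_i^{-1}\otimes f_i,$$
and we put $[r]=(v^r-v^{-r})/(v-v^{-1})$. The quasi-$R$-matrix
\cite[Chapter 4]{Lu1} is the unique sum $\Theta=\sum_{j\geq0}\Theta_j$
with $\Theta_0=1$ and $\Delta(u)\Theta=\Theta\overline{\Delta}(u)$ for
all $u\in{\bf U}$, where $\Theta_j$ is a formal sum of tensors of degree
$j$ in the $e_i$ on the left and of degree $j$ in the $f_i$ on the
right. We have
\begin{equation}\label{theta1}
\Theta_1=-(v-v^{-1})\sum_i e_i\otimes f_i .
\end{equation}

Let $\V$ be the natural module with basis $x_a$ $(a\in\C)$, so that
$f_ix_i=x_{i+1}$ and $e_ix_{i+1}=x_i$. For $a\in\C^n$, put
$x_a=x_{a_1}\otimes\cdots\otimes x_{a_n}$. The operators
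\begin{equation*}
x_aH_i=\begin{cases}
v\,x_a, & \text{if $a_i=a_{i+1}$},\\
x_{s_ia}+(v-v^{-1})x_a, & \text{if $a_i-a_{i+1}\in\Z_{>0}$},\\
x_{s_ia}, & \text{otherwise},
\end{cases}
\end{equation*}
satisfy the braid relations and commute with ${\bf U}$. We write $H_w$
for their product along a reduced word of a permutation $w$.

Fix a linear ordering on $\C$ in which every coset of $\Z$ is an
interval with its usual ordering. We call $a\in\C^n$ {\it increasing}
if it is weakly increasing in this ordering. There is a unique
antilinear involution of $\V^{\otimes n}$ which fixes $x_a$ for
increasing $a$ and satisfies $\overline{xH_i}=\overline{x}H_i^{-1}$. It
commutes with $e_i$ and $f_i$, and
\begin{equation}\label{bar}
\overline{x\otimes x'}=\Theta(\overline{x}\otimes\overline{x'})\qquad
(x\in\V^{\otimes m},\ x'\in\V^{\otimes n});
\end{equation}
see \cite{FKK} and \cite[27.3]{Lu1}.

\subsection{Lusztig-Vogan modules}
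Let $K$ be spherical. For $z\in(\C/\Z)^n$, consider the $K$-equivariant
coherent $z$-twisted $D$-modules $\cM$ on the flag variety. They are
holonomic. For $a\in\C^n$ in the class $z$, we have the cohomology
modules $H^j(a,\cM)\in\cC(K)$. We normalize $a$ so that the delta
module at the base point gives the Verma module with coordinates $a$.
Let $\pi_i$ be the $\mathbb{P}^1$-fibration attached to $s_i$. We call
$\cM$ {\it $i$-constant} if $z_i=z_{i+1}$ and $\cM$ is a pull-back
along $\pi_i$.

Let $\mathbb{L}(K)$ be the $\mathbb{Q}(v)$-space with a basis formed by
the simple modules $\cM$, for all $z$. Let $I_w$ be the intertwining
functor attached to $w$, defined by the direct image with proper
support. For simple $\cM$, put
\begin{equation}\label{wgraph}
H_i\cM=\begin{cases}
I_{s_i}\cM, & \text{if $z_i\neq z_{i+1}$},\\
-v^{-1}\cM, & \text{if $\cM$ is $i$-constant},\\
v\cM+\pi_i^*\pi_{i*}\cM, & \text{otherwise}.
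\end{cases}
\end{equation}
In the first case $I_{s_i}\cM$ is simple, and $I_{s_i}^2\cM\simeq\cM$.
In the last case $\pi_i^*\pi_{i*}\cM$, suitably shifted, is a direct
sum of $i$-constant simple modules by the decomposition theorem. For
symmetric $K$, \eqref{wgraph} is the Lusztig-Vogan module in its basis
of irreducible objects, and its coefficients are computed by the KLV
algorithm \cite{LV,Vo}. We use the following standard facts
\cite{BB1,BB2,BB3}.
\begin{itemize}
\item[(L1)] If $a$ is increasing, then $H^j(a,\cM)=0$ for $j>0$. For
simple $\cM$, we have $H^0(a,\cM)=0$ if and only if $\cM$ is
$i$-constant for some $i$ with $a_i=a_{i+1}$. The remaining $\cM$ give
each simple object of $\cC(K)$ with infinitesimal character $a$ exactly
once.

\item[(L2)] The Euler characteristic
$\chi(a,\cM)=\sum_j(-1)^j[H^j(a,\cM)]$ satisfies
$\chi(s_ia,\cM)=\chi(a,H_i\cM)$ at $v=1$.

\item[(L3)] Give a simple $\cM$ weight $0$, and normalize $I_w$ so that
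the pull-back in its definition preserves weights. Then
$$H_w\cM=\sum_{j,r}(-1)^jv^{-r}\,{\rm gr}_r\,\mathscr{H}^j(I_w\cM),$$
where ${\rm gr}$ refers to the weight filtration. In particular, the
$H_i$ satisfy the braid relations.
\end{itemize}
For $z$ of finite order, weights have their classical meaning. For
general $z$ they are those of mixed twistor $D$-modules, where every
semisimple holonomic module has a canonical pure lift \cite{Mo1,Mo2}.
For a simple reflection, (L3) comes from the triangle relating
$I_{s_i}$, the identity and $\pi_i^*\pi_{i*}$, and the general case
follows by composition.

\begin{df}{\rm
Let $\E(K)$ be the space spanned by the tensors $x_a\otimes\cM$, where
$a$ lies in the twist of $\cM$, subject to
$x_aH_i\otimes\cM=x_a\otimes H_i\cM$. It is a ${\bf U}$-module through
the first factor.}
\end{df}

For increasing $a$, the corresponding weight space of $\E(K)$ is the
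quotient of the relevant part of $\mathbb{L}(K)$ by the images of
$H_i-v$, for those $i$ with $a_i=a_{i+1}$. By \eqref{wgraph}, such an
image is spanned by the $i$-constant simple modules. So by (L1), {\it
the simple objects of $\cC(K)$ form a basis of $\E(K)$}, where
$H^0(a,\cM)$ is identified with $x_a\otimes\cM$. For any $a$, the
element $x_a\otimes\cM$ has coefficients in $\Z[v,v^{-1}]$, and by (L2)
it specializes to $\chi(a,\cM)$ at $v=1$. Finally,
$\overline{x\otimes\cM}=\overline{x}\otimes\cM$ defines an antilinear
involution of $\E(K)$, by \eqref{wgraph}. It fixes the simple objects
and commutes with $e_i$ and $f_i$.

\section{Induced modules and canonical bases}
Let $V=\C^m$ and $W=\C^n$, and let $K'\subset GL(V)$ and
$K''\subset GL(W)$ be spherical. We treat two cases together. For
$\epsilon=+$ we regard $W$ as even, and for $\epsilon=-$ as odd. Then
$\g=\gl(V\oplus W)$ is $\gl_{m+n}$ or $\gl_{m|n}$, respectively, and
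$$\g=\g_{-1}\oplus\g_0\oplus\g_1,\qquad
\g_0=\gl(V)\oplus\gl(W),\qquad \g_{-1}=V^*\otimes W.$$

\subsection{Shapovalov maps}
Let $X=X'\boxtimes X''$ be a simple $(\g_0,K'\times K'')$-module. Put
$$M^\epsilon(X)=U(\g)\otimes_{U(\g_0+\g_1)}X
=\bigoplus_{l\geq0}M_l^\epsilon(X),\qquad
M^\epsilon_l(X)=S^l(\g_{-1})\otimes X.$$
This is a generalized Verma module for $\epsilon=+$, and a Kac module
for $\epsilon=-$. Its grading is given by the eigenvalues of the
identity matrix of $\gl(V)$, so it has a unique simple quotient
$L^\epsilon(X)=\bigoplus_lL_l^\epsilon(X)$. We say that a simple module
$Y$ has {\it depth} $l$ (relative to $X$) if this matrix acts on $Y$ as
on $M^\epsilon_l(X)$.

\begin{lem}\label{shap}
There exist $\mu_l,\sigma_l\in\cH_l\otimes\cH_l$, depending only on
$l$, with the following property. For simple $X$ and $Y$, the
multiplicities $[M_l^\epsilon(X):Y]$ and $[L^\epsilon_l(X):Y]$ are the
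ranks of $\mu_l$ and $\sigma_l$, respectively, on
$$\begin{cases}
N_l^*(X',Y')\otimes N_l(X'',Y''), & \text{if $\epsilon=+$},\\
N_l^*(X',Y')\otimes N_l(X'',Y'')^\flat, & \text{if $\epsilon=-$}.
\end{cases}$$
Moreover, $\sigma_1=y_1\otimes1+1\otimes y_1$.
\end{lem}
\pf Consider
$X\otimes\g_{-1}^{\otimes l}=(X'\otimes(V^*)^{\otimes l})\boxtimes
(X''\otimes W^{\otimes l})$. Let $\cH_l\otimes\cH_l$ act on it, using
the sign rule for the permutations and the supertrace form for
$\Omega$. When $W$ is odd, this is the usual action twisted by
$1\otimes\flat$. The symmetric group acts on $\g_{-1}^{\otimes l}$
through the diagonal, and we take for $\mu_l$ its symmetrizer.

We have a surjection $X\otimes\g_{-1}^{\otimes l}\to M^\epsilon_l(X)$,
where the factors act on $X$ in order. Identify $\g_1^*$ with $\g_{-1}$
by the supertrace form, so that the action of $\g_1$ becomes a map
$M^\epsilon_l(X)\to M^\epsilon_{l-1}(X)\otimes\g_{-1}$. For
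$\xi\in\g_1$, $\eta\in\g_{-1}$ and dual bases $u_\alpha,u^\alpha$ of
$\g_0$, invariance of the form gives
$[\xi,\eta]=-\sum_\alpha(\xi,[u^\alpha,\eta])u_\alpha$. Commuting $\xi$
through the factors, we find that this map lifts, up to sign, to
$$D_l=\sum_{j=1}^l(c_j\otimes c_j)(y_j\otimes1+1\otimes y_j),$$
where $c_j$ is the cycle which moves the $j$th factor to the $l$th
place. The computation uses only the bracket, the form and the symmetry
of superspaces, so it is the same for both values of $\epsilon$.

A vector of $M_l^\epsilon(X)$ maps to zero in $L^\epsilon(X)$ if and
only if every product of $l$ elements of $\g_1$ annihilates it. Hence
$L^\epsilon_l(X)$ is isomorphic to the image of
$\sigma_l=D_1D_2\cdots D_l$. Now apply the exact functor $\Mult_Y$.
\qed

\subsection{Canonical elements}
Let $\Theta^\epsilon_j$ be obtained from $\Theta_j$ by the substitution
\begin{equation}\label{subst}
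f_i\longmapsto f_{\epsilon(i+m)}\qquad(i\in\C)
\end{equation}
in the second factor. It acts on $\E(K')\otimes\E(K'')$, whose basis we
identify with the simple modules $X=X'\boxtimes X''$. It raises the
depth by $j$, and its matrix entries lie in $\Z[v,v^{-1}]$
\cite[24.1.6]{Lu1}. On this space, the bar denotes the antilinear map
fixing the basis. For a vector $u$, let $[u]_{>0}$ be obtained by
keeping only the positive powers of $v$ in each coefficient.

\begin{df}\label{canonical}{\rm
For a simple module $X$, put $\ell^\epsilon_0(X)=X$ and
\begin{equation}\label{rec}
\ell^\epsilon_k(X)=\Bigl[\ \sum_{j=1}^k\Theta_j^\epsilon\,
\overline{\ell^\epsilon_{k-j}(X)}\ \Bigr]_{>0}\qquad(k\geq1).
\end{equation}
We call $\ell^\epsilon(X)=\sum_k\ell_k^\epsilon(X)
=\sum_Y\ell^\epsilon_{YX}(v)\,Y$ the {\it canonical element} of $X$. We
denote by $(d^\epsilon_{YX}(v))$ the inverse of the unitriangular matrix
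$(\ell^\epsilon_{YX}(v))$.}
\end{df}

Put $\psi^\epsilon(u)=\sum_j\Theta^\epsilon_j\overline{u}$. If a
$\psi^\epsilon$-invariant element is the sum of $X$ and of terms of
positive depth with coefficients in $v\Z[v]$, then its components
satisfy \eqref{rec}, and so it equals $\ell^\epsilon(X)$.

\subsection{Generalized Verma modules}
The case $\epsilon=+$ is an application of the usual geometric method.

\begin{prop}\label{even}
The element $\ell^+(X)$ is $\psi^+$-invariant. We have
$d^+_{YX}(v)\in\Z_{\geq0}[v]$ and $[M^+(X):L^+(Y)]=d^+_{YX}(1)$. In
particular, for $k\geq0$ and at $v=1$,
\begin{equation}\label{evenformula}
[L_k^+(X)]=\sum_{j=0}^k\bigl[M^+_{k-j}(\ell_j^+(X))\bigr].
\end{equation}
\end{prop}
\pf Let $P\subset GL_{m+n}$ be the parabolic subgroup with Lie algebra
$\g_0+\g_1$, and let $K_P\subset P$ be the preimage of $K'\times K''$.
It is spherical. The closed $P$-orbit in the flag variety is the
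product of the flag varieties of $V$ and $W$. Let $\iota$ be its
inclusion, and define $\Phi:\E(K')\otimes\E(K'')\to\E(K_P)$ by
$$(x_{a'}\otimes\cM')\otimes(x_{a''}\otimes\cM'')\longmapsto
x_a\otimes\iota_*(\cM'\boxtimes\cM''),$$
where $a$ is the concatenation of $a'$ and $a''-(m,\ldots,m)$. This is
well-defined, since $\iota_*$ commutes with $H_i$ for $i\neq m$. By
\eqref{bar} and \eqref{subst},
\begin{equation}\label{phibar}
\Phi(\psi^+u)=\overline{\Phi(u)}.
\end{equation}

Let $a',a''$ be increasing, let $\cM=\cM'\boxtimes\cM''$ be simple, and
suppose that they represent $X\neq0$. The normal bundle of the closed
orbit is trivial with fiber $\g_{-1}$, and the cohomology of
$\iota_*\cM$ is induced from that of $\cM$. Hence $\Phi(X)$ specializes
to $[M^+(X)]$ at $v=1$.

Let $b$ be the increasing rearrangement of $a$, and write $x_a=x_bH_w$
with $w$ as short as possible. Then $w$ is minimal in its coset
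$w(S_m\times S_n)$. Therefore $I_w\iota_*\cM=j_!\cM_w$, where $j$ is
the inclusion of a $P$-orbit, which is an affine morphism, and $\cM_w$
is the pull-back of $\cM$ along the affine space bundle from this orbit
to the closed one. The module $j_!\cM_w$ has weights $\leq0$, and its
part of weight $0$ is the simple module $j_{!*}\cM_w$. By (L3) and
(L1), the coefficients of $\Phi(X)=x_b\otimes H_w\iota_*\cM$ therefore
lie in $\Z_{\geq0}[v]$, and their constant terms add up to at most $1$.
Comparing with the value at $v=1$, we get
$$\Phi(X)=\sum_Yd_{YX}(v)\,L^+(Y),\qquad d_{YX}(1)=[M^+(X):L^+(Y)].$$
Here $d_{XX}$ is a power of $v$, and every other $Y$ that occurs has
positive depth. The coefficient of $L^+(X)$ in \eqref{phibar}, for
$u=X$, shows that $d_{XX}=1$. Hence $d_{YX}\in v\Z_{\geq0}[v]$ for
$Y\neq X$.

It follows that $\Phi$ is injective, and that $\Phi^{-1}(L^+(X))$ is
the sum of $X$ and of terms of positive depth with coefficients in
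$v\Z[v]$. This element is $\psi^+$-invariant by \eqref{phibar}, so it
equals $\ell^+(X)$. Thus $d_{YX}=d^+_{YX}$, and all the assertions
follow. \qed\vskip 3mm

Next, we show that the action of $f_i$ on $\E(K)$ can be read off from
the modules $N_1(X,Y)$. This will allow us to compare different groups.

\begin{lem}\label{jordan}
Let $K$ be spherical, and let $X,Y\in\cC(K)$ be simple. Let $J_r$ be
the number of Jordan blocks of $y_1$ on $N_1(X,Y)$ of size $r$ and
eigenvalue $i$. Then the coefficient of $Y$ in $f_iX$ is
$\sum_rJ_r[r]$.
\end{lem}
\pf The coefficient is bar-invariant, so it equals $c=\sum_rc_r[r]$ for
some integers $c_r$. Take any $m\geq1$. We apply Proposition \ref{even}
with $K''=K$, and with $K'$ the group of unipotent upper triangular
matrices in $GL_m$. Put $h=i-m$. Let $X'$ and $Y'$ be the simple Verma
modules with coordinates $(h+1,\ldots,h+1)$ and $(h,h+1,\ldots,h+1)$.

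Modulo the other simple $D$-modules, each $H_j$ acts by $v$ on the delta
module. So the coefficient of $Y'$ in $e_hX'$ is
$\sum_{j=1}^mv^{j-m}v^{j-1}=[m]$. On the other hand, $X'\otimes V^*$ is
filtered by $m$ Verma modules, each of which has socle $Y'$ and
contains $Y'$ once. The only eigenvalue of $y_1$ on it is $-i$. We have
$(y_1+i)^{m-1}\neq0$, since one matrix entry of this operator contains
the product of all the simple negative root vectors as a term of top
degree. Its image is a non-zero submodule, and so has $Y'$ as a
composition factor. Hence $N_1^*(X',Y')$ is a single Jordan block of
size $m$.

We now compute $[M^+(X'\boxtimes X):L^+(Y'\boxtimes Y)]$ in two ways.
By Lemma \ref{shap}, it is the nullity of $\sigma_1$, which is
$\sum_rJ_r\min(m,r)$. By Proposition \ref{even} and \eqref{theta1}, it
is the value of $[(v-v^{-1})[m]c]_{>0}$ at $v=1$. Since $[m][r]$ is a
sum of $\min(m,r)$ quantum integers, this value is
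$\sum_rc_r\min(m,r)$. The two expressions agree for all $m\geq 1$, and
taking second differences in $m$ gives $c_r=J_r$. \qed

\section{Mirror modules}
Throughout this section, we fix $k\geq1$.

\subsection{Branching diagrams}
By a {\it tower} we mean a sequence of categories $\cC_0,\ldots,\cC_k$
as in \ref{mult}, with exact functors $T:\cC_j\to\cC_{j+1}$ and natural
actions of $\cH_l$ on $T^l$, compatible with the inclusions
$\cH_j\otimes\cH_l\subset\cH_{j+l}$. The summands $T_\nu$ are defined as
before. For example, $\cC(K)$ gives a constant tower. Twisting all the
actions by $\flat$ gives a new tower, in which we denote an object $X$
by $X^\flat$.

\begin{df}{\rm
Let $X\in\cC_0$ be simple. The {\it vertices} of $X$ are the pairs
$(\nu,Y)$, where $|\nu|\leq k$ and $Y$ is a composition factor of
$T_\nu X$. To two vertices $(\nu,Y)$ and $(\nu\sqcup\nu',Z)$ we attach
the $\cH_{|\nu'|}$-module $\Mult_Z(T_{\nu'}Y)$. If it is non-zero, then
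we call the second vertex a {\it descendant} of the first.

A simple object $\widetilde X$ of another tower {\it covers} $X$ if
there is an injection from the vertices of $X$ to those of
$\widetilde X$ such that
\begin{itemize}
\item[(1)] it preserves $\nu$, and the attached modules up to
isomorphism,
\item[(2)] every descendant of a vertex outside the image is outside
the image.
\end{itemize}
A {\it mirror} of a simple module $X\in\cC(K)$ is a simple module
$\widetilde X\in\cC(\widetilde K)$ which covers $X^\flat$, where
$\widetilde K$ is a symmetric subgroup of some general linear group.}
\end{df}

The covering relation is transitive. Our aim in this section is the
following.

\begin{thm}\label{mirror}
If $K$ is symmetric, then every simple module in $\cC(K)$ has a mirror.
\end{thm}

\subsection{Invariants}
Let $K\subset GL(V)$ be symmetric. Let $\chi$ be a character
$\det^{\chi_+}\boxtimes\det^{\chi_-}$ if $K=GL(V_+)\times GL(V_-)$, and
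the trivial character otherwise. For $d\geq 0$, put
$$\F_dX={\rm Hom}_K(\chi,X\otimes V^{\otimes d}).$$
This is an exact functor to finite dimensional $\cH_d$-modules. For
$d\geq2$, we define one more operator $\gamma$ on it. If
$K=GL(V_+)\times GL(V_-)$, then $\gamma$ acts on the last tensor factor,
by $\pm1$ on $V_\pm$. Otherwise, $\gamma$ contracts the last two
factors and inserts the invariant tensor in their place.

Let $\cB_d$ be the algebra generated by $\cH_d$ and $\gamma$, subject to
$\gamma$ commuting with $\cH_{d-2}$. For $d\geq k+2$, the finite
dimensional modules over $\cB_d,\cB_{d-1},\ldots,\cB_{d-k}$ form a
tower, under restriction along $\cH_j\otimes\cB_{d-j}\to\cB_d$. Since
$\F_{d-j}T^jX=\F_dX$, the functors $\F$ form a morphism of towers.

\begin{lem}\label{invariants}
Let $X\in\cC(K)$ be simple and $d\geq k+2$. If $\F_dX\neq0$, then it is
a simple $\cB_d$-module and $X$ covers it. The image of the
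corresponding injection consists of the vertices $(\nu,Y)$ with
$\F_{d-|\nu|}Y\neq0$.
\end{lem}
\pf Let $\gl(V)=\mathfrak{k}\oplus\mathfrak{s}$ be the Cartan
decomposition. The functor $\F_d$ is represented by the projective
$(\gl(V),K)$-module
$$Q=U(\gl(V))\otimes_{U(\mathfrak{k})}(\chi\otimes(V^*)^{\otimes d}).$$
So it takes the simple modules which it does not annihilate to pairwise
non-isomorphic simple modules over ${\rm End}(Q)$.

The graded algebra associated with ${\rm End}(Q)$ consists of the
$K$-equivariant polynomial maps
$\mathfrak{s}\to{\rm End}(V^{\otimes d})$. By the first fundamental
theorem of invariant theory (cf.\cite{Pr}), it is generated by the
permutations, by $\gamma$, by the action of $p\in\mathfrak{s}$ on a
single tensor factor, and by the functions ${\rm tr}(p^r)$. These are
symbols of elements of $\cB_d$ and of the center of $U(\gl(V))$. Hence
$\cB_d$ and the center generate ${\rm End}(Q)$.

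Thus $\F_d$ takes the simple modules of one infinitesimal character to
zero or to pairwise non-isomorphic simple $\cB_d$-modules. The same
holds for $\F_{d-|\nu|}$ and the composition factors of $T_\nu X$. By
the uniqueness in \ref{mult}, $\F$ preserves the multiplicity spaces of
the surviving factors, with their $\cH$-actions. Finally, if $\F$
annihilates $Y$, then it annihilates $T^lY$, which gives condition (2).
\qed

\subsection{Unitary groups}
Let us prove Theorem \ref{mirror} for $K=GL(V_+)\times GL(V_-)$. Put
$u_\pm=\chi_\pm-\dim V_\pm$. The operator $\gamma$ commutes with
$y_1,\ldots,y_{d-1}$, and together with the $s_i$ it defines an action
of the Weyl group of type $B_d$. Write $y_d=y'+y''$ according to
$\gl(V)=\mathfrak{k}\oplus\mathfrak{s}$. Then $y''$ anticommutes with
$\gamma$. Since $\mathfrak{k}$ acts on the whole tensor product by
$\chi$, the operator $y'$ equals $u_\pm$ where the last factor lies in
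$V_\pm$. Hence
\begin{equation}\label{typeB}
\gamma y_d+y_d\gamma=(u_++u_-)\gamma+u_+-u_- .
\end{equation}
So $\F_dX$ is a module over the graded affine Hecke algebra of type
$B_d$ defined by these relations, which we denote by $\cB_d(u_+,u_-)$.
This is the construction of \cite{EFM}. Note that $\flat$ extends, by
fixing $\gamma$, to an isomorphism from $\cB_d(-u_+,-u_-)$ to
$\cB_d(u_+,u_-)$.

\begin{lem}\label{surj}
Let $u_\pm\in\Z$. Every finite dimensional simple
$\cB_d(u_+,u_-)$-module is of the form $\F_d\widetilde X$, for a simple
Harish-Chandra module $\widetilde X$ of $U(d,d)$ and
$\chi_\pm=u_\pm+d$.
\end{lem}
\pf The algebra $\cB_d(u_+,u_-)$ is free of rank $2^dd!$ over
$\C[y_1,\ldots,y_d]$. The module $P(\xi)$ induced from a character
$\xi\in\C^d$ of this subalgebra is simple for generic $\xi$
(cf.\cite{Lu2}), and every finite dimensional simple module is a
quotient of some $P(\xi)$.

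A minimal parabolic subgroup of $U(d,d)$ has Levi factor
$MA=(\C^\times)^d$ with $M=U(1)^d$, and $V$ contains each coordinate
character $t_i$ of $M$ twice. Consider the principal series $I$ induced
from $\chi|_M\otimes(t_1\cdots t_d)^{-1}$ and a character of $A$. By
Frobenius reciprocity, $\F_dI$ is the weight space of $V^{\otimes d}$
of weight $t_1\cdots t_d$. It has dimension $2^dd!$, and the operators
depend polynomially on the character of $A$.

The module $I\otimes V^{\otimes d}$ is filtered by principal series,
indexed by sequences of $d$ weights of $V$, and on each of them $y_j$
acts by the coordinate of the infinitesimal character which is raised
at the $j$th step. Choose a sequence restricting to $(t_1,\ldots,t_d)$
on $M$. It shows that $\F_dI$ has a joint eigenvalue $\xi$ which runs
bijectively over $\C^d$, as an affine function of the character of $A$.
For generic $\xi$, we obtain $\F_dI\simeq P(\xi)$ by comparing
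dimensions. Hence the two modules have the same traces for all $\xi$,
and so the same composition factors. The assertion now follows from
Lemma \ref{invariants}. \qed\vskip 3mm

Now let $X\in\cC(K)$ be simple, and choose one $K$-type $\tau$ in each
of its finitely many vertices $(\nu,Y)$. Take $\chi_+=\chi_-$ so large
that every $\chi\otimes\tau^*$ is a polynomial representation. Its
degree is $d-|\nu|$ for one integer $d$, and we may assume that
$d\geq k+2$. Then $\F_{d-|\nu|}Y\neq0$ for all vertices, so $X$ and
$\F_dX$ cover each other. By Lemma \ref{surj}, we have
$(\F_dX)^\flat\simeq\F_d\widetilde X$ for a simple module
$\widetilde X$ of $U(d,d)$. By Lemma \ref{invariants}, $\widetilde X$
is a mirror of $X$. \qed

\subsection{Real and quaternionic groups}
It remains to treat $K=O(V)$ and $K=Sp(V)$. In this subsection, we
regard $V$ as purely even in the first case and as purely odd in the
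second, so that $K$ always preserves a supersymmetric form. Let $\delta$
be the superdimension of $V$. Permutations, contractions, Schur functors
$S_\lambda$ and $\Omega$ are now taken in the sense of superspaces, and
we add $\delta/2$ to each $y_i$. Let $C_\zeta^\delta$ be the one
dimensional module on which $\gl(V)$ acts by $\zeta\cdot{\rm str}$ and
$K$ acts trivially.

For odd $V$, these conventions twist the actions by $\flat$, and the
added constant can be removed by tensoring with some $C^\delta_\zeta$.
So it is enough to prove, with the new conventions, that {\it a simple
module $X\in\cC(K)$ is covered by a simple module attached to a space
of the opposite parity}.

Every irreducible $K$-module occurs in $V^{\otimes d}$ for all large
$d$ of one parity. So we can fix $D\geq k+2$ such that
$\F_{D-|\nu|}Y\neq0$ for all vertices $(\nu,Y)$ of $X$. We denote
normalized parabolic induction by $\times$.\vskip 3mm

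\noindent\textsc{Step 1.} We first show that superdimensions may be
treated as complex parameters. Consider an orthogonal sum
$V_0\oplus\cdots\oplus V_r$ of spaces of the same parity, with
superdimensions $\delta_j$, and modules $X_j$ attached to $V_j$.
Evaluation at the identity gives
\begin{equation}\label{frob}
\F_d(X_0\times\cdots\times X_r)=
\bigoplus_{f:\{1,\ldots,d\}\to\{0,\ldots,r\}}\
\bigotimes_{j=0}^r\F_{|f^{-1}(j)|}X_j .
\end{equation}
Let $u^\alpha$ be a basis of the nilradical of the parabolic
subalgebra, let $u_\alpha$ be the dual basis of the opposite
nilradical, and let $\theta$ be the Cartan involution. At the identity,
the nilradical acts by zero. So $u_\alpha$ acts as the element
$u_\alpha+\theta u_\alpha$ of $\mathfrak{k}$, which can be moved to the
tensor factors. Hence, on the right side of \eqref{frob},
\begin{equation*}
\Omega_{0i}=\Omega_{0i}^{\rm Levi}+\rho_i-\sum_\alpha\sum_{j=1}^d
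(u^\alpha)_i\,(u_\alpha+\theta u_\alpha)_j .
\end{equation*}
Here $\rho_i$ acts on the $i$th factor, and it is a scalar on each
block, linear in the $\delta_j$. The terms with $j=i$ have the same
form. The terms with $j\neq i$ are transpositions of factors from two
blocks, and contractions in one block followed by insertions in
another. Therefore the action of $\cB_D$ on \eqref{frob} is expressed
through the operators $s_i$, $y_i$, the contractions and the insertions
on the spaces $\F_dX_j$ $(d\leq D)$. The formulas are polynomial in the
$\delta_j$, and they are the same for both parities.

Suppose that $X_j=S_\lambda(V_j)\otimes C_\zeta^{\delta_j}$ and
$|\delta_j|\geq|\lambda|+D$. By the fundamental theorems of invariant
theory, $\F_dX_j$ is the image of a Young symmetrizer on the space with
a basis formed by the perfect matchings of $|\lambda|+d$ points. The
operators on it are polynomial in $\delta_j$ and $\zeta$, and again
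independent of the parity. So we may substitute any complex number for
the superdimension of such a factor. In particular, for any Harish-Chandra
module $Z\in\cC(K)$, we have a polynomial family of $\cB_D$-modules
$$A(Z;t,\zeta)=\F_D(Z\times C^{t_1}_{\zeta_1}\times\cdots\times
C^{t_r}_{\zeta_r})\qquad(t,\zeta\in\C^r),$$
which is an exact functor of $Z$. The relations of $\cB_D$ hold by
Zariski density.\vskip 3mm

\noindent\textsc{Step 2.} We claim that for $(t,\zeta)$ in a non-empty
Zariski open set, $A(X;t,\zeta)$ is simple and covers $X$. The
dimension of the module is fixed, so this condition is expressed by a
first order formula in the matrix entries. By Chevalley's theorem, it
defines a constructible set. It suffices to show that this set is
dense.

Let $t_j$ be superdimensions of spaces of the parity of $V$, with
$|t_j|\geq D$, and put
$C=C^{t_1}_{\zeta_1}\times\cdots\times C^{t_r}_{\zeta_r}$. For $\zeta$
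outside a countable union of hyperplanes, $Y\times C$ is simple for
every vertex $(\nu,Y)$ of $X$, by the generic irreducibility of
parabolic induction \cite{SV,Re}. Non-isomorphic $Y$ give
non-isomorphic $Y\times C$, since by the Langlands classification the
Grothendieck ring under $\times$ is a polynomial ring.

Let $\Sigma$ be the finite set of all entries of the multisets $\nu$
occurring in the vertices of $X$. We may also assume that no $\zeta_j$
lies in $\Sigma+\frac12\Z$. By the tensor identity, $T^l(Y\times C)$ is
filtered by $T^lY\times C$ and by modules on which some $y_i$ has its
eigenvalues in $\bigcup_j(\zeta_j+\frac12\Z)$. On $T^lY\times C$, the
algebra $\cH_l$ acts through $T^lY$. For the $y_i$, this holds because
they are differences of Casimir operators, and the constant $\delta/2$
compensates for the change of rank. So
$T_\nu(Y\times C)\simeq T_\nu Y\times C$ whenever the entries of $\nu$
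lie in $\Sigma$, and $Y\mapsto Y\times C$ shows that $X\times C$ covers
$X$.

By \eqref{frob} and the choice of $D$, the functor $\F$ annihilates
none of the modules $Y\times C$. By Lemma \ref{invariants},
$A(X;t,\zeta)=\F_D(X\times C)$ is simple and covers $X$. The points
$(t,\zeta)$ considered are Zariski dense, which proves the
claim.\vskip 3mm

\noindent\textsc{Step 3.} Let $U$ be the space of the parity of $V$
with superdimension $\kappa=1$ or $\kappa=-2$. The corresponding real
group is $\mathbb{R}^\times$ or $\mathbb{H}^\times$. Let $\sigma$ be an
irreducible representation of it. Let $\lambda(0),\lambda(1),\ldots$ be
the partitions $\lambda$ for which $S_\lambda(U)\simeq\sigma$ as modules
over the isometry group $K_U$, so that $|\lambda(a)|=|\lambda(0)|+2a$.
There exists $\eta\in\C$ such that
$\sigma\simeq S_{\lambda(a)}(U)\otimes C^\kappa_{\eta-2a/\kappa}$ for
all $a$. For a space $V'$ of the same parity and superdimension $t$,
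put
\begin{equation*}
\zeta(a,t)=\eta-\frac{2a}{\kappa}-\frac{t+\kappa}2,\qquad
R(a,t)=S_{\lambda(a)}(U\oplus V')\otimes
C^{\,t+\kappa}_{\eta-2a/\kappa-t/2}.
\end{equation*}
By Frobenius reciprocity, $R(a,t)$ is a submodule of
$\sigma\times C^t_{\zeta(a,t)}$, induced from the stabilizer of $V'$. We
claim that there exists $a_0$ such that
\begin{equation}\label{small}
\F_dR(a,t)=\F_d(\sigma\times C^t_{\zeta(a,t)})\qquad
(d\leq D,\ a\geq a_0,\ |t|\geq|\lambda(a)|+D).
\end{equation}

First fix $t=t_0$ with $|t_0|\geq D$. As a module over the isometry
group of $U\oplus V'$, the induced module does not depend on $a$. It
consists of the regular $K_U$-equivariant $\sigma$-valued functions on
the variety of maps $U\oplus V'\to U$ whose adjoint is an isometric
embedding. This variety is closed in ${\rm Hom}(U\oplus V',U)$, so
every such function extends to an equivariant polynomial. By the Cauchy
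decomposition, these polynomials form the sum of the modules
$S_{\lambda(a)}(U\oplus V')$ for $a\geq0$. Hence the subspaces
$R(a,t_0)$ span the induced module. They increase with $a$, since there
is an invariant quadratic polynomial which equals $1$ on the variety.
So the equality in \eqref{small} holds for $t=t_0$ and all large $a$.

Now let $t$ vary. The dimension of the right side of \eqref{small} is
independent of $t$ for $|t|\geq D$, by \eqref{frob}. For
$|t|\geq|\lambda(a)|+D$, the dimension of the left side is at least its
value at $t_0$, because the matchings always span the invariants and
are now linearly independent. This proves \eqref{small}.\vskip 3mm

\noindent\textsc{Step 4.} By Harish-Chandra's subquotient theorem, $X$
is a subquotient of $I=\sigma_1\times\cdots\times\sigma_r$ with each
$\sigma_j$ as in Step 3. Choose $a_1,\ldots,a_r$ sufficiently large.
Let $\zeta(a,t)\in\C^r$ have the entries $\zeta(a_j,t_j)$, formed with
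$\sigma_j$. By Step 1, we have a polynomial family
$$B(a,t)=\F_D\bigl(R(a_1,t_1)\times\cdots\times R(a_r,t_r)\bigr)\qquad
(t\in\C^r).$$
Suppose that the $t_j$ are superdimensions of large spaces of the
parity of $V$. The product $\times$ is commutative in the Grothendieck
ring, so by \eqref{frob} and \eqref{small} the modules $B(a,t)$ and
$A(I;t,\zeta(a,t))$ have the same composition factors. The trace of
each element of $\cB_D$ on either module is a polynomial in $t$. Hence
the traces agree, and so do the composition factors, for all
$t\in\C^r$.

Now let each $t_j+\kappa$ be the superdimension of a large space of the
{\it opposite} parity. Then $B(a,t)=\F_D\widetilde I$, where
$\widetilde I$ is induced from finite dimensional representations
attached to these spaces. As $a$ and $t$ vary in this way, the points
$(t,\zeta(a,t))$ are Zariski dense in $\C^{2r}$, because their closure
contains a product of infinite families of parallel lines. So by Step
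2, we may assume that $A(X;t,\zeta(a,t))$ is simple and covers $X$. It
is a subquotient of $A(I;t,\zeta(a,t))$, and hence a composition factor
of $\F_D\widetilde I$. By Lemma \ref{invariants}, it is isomorphic to
$\F_D\widetilde X$ for a composition factor $\widetilde X$ of
$\widetilde I$, and $\widetilde X$ covers it. Thus $\widetilde X$
covers $X$. This completes the proof of Theorem \ref{mirror}. \qed

\section{Representations of real Lie supergroups}
We return to the notation of Section 3, with $\g=\gl_{m|n}$. A
Harish-Chandra module of one of the supergroups \eqref{forms} is a
$(\g,K'\times K'')$-supermodule of finite length, where $K'$ and $K''$
are symmetric subgroups of the same type. The modules $L^-(X)$ form a
complete list of the simple ones (cf.\cite{CM}). Indeed, a simple
module has non-zero $\g_1$-invariants, and so it is a quotient of a Kac
module.

\subsection{Character formula}
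\begin{thm}\label{main}
Let $K'$ be spherical and let $K''$ be symmetric. Let
$X=X'\boxtimes X''$ be a simple $(\g_0,K'\times K'')$-module.
\begin{itemize}
\item[(1)] The canonical element $\ell^-(X)$ is $\psi^-$-invariant. For
$k\geq0$, we have
\begin{equation}\label{superformula}
[L_k^-(X)]=\sum_{j=0}^k\bigl[\Lambda^{k-j}(V^*\otimes W)\otimes
\ell_j^-(X)|_{v=1}\bigr]
\end{equation}
in the Grothendieck group of $(\g_0,K'\times K'')$-modules.

\item[(2)] For every simple $Y$, we have $d^-_{YX}(v)\in\Z_{\geq0}[v]$
and
$$[M^-(X):L^-(Y)]=d^-_{YX}(1).$$

\item[(3)] Let $\widetilde X''$ be a mirror of $X''$, for a given $k$.
Let $Y=Y'\boxtimes Y''$, where $Y''$ is a vertex of $X''$, and let
$\widetilde Y''$ be the corresponding vertex of $\widetilde X''$. Then
$$[M^-(X):L^-(Y)]=
[M^+(X'\boxtimes\widetilde X''):L^+(Y'\boxtimes\widetilde Y'')].$$
\end{itemize}
\end{thm}
\pf Fix $k\geq 1$, and take a mirror $\widetilde X''$ by Theorem
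\ref{mirror}. A vertex $(\nu,Y'')$ of a Harish-Chandra module is
determined by $Y''$, so we identify the two. Let $\pi$ be the linear
map on the span of the vertices of $\widetilde X''$ which sends
$\widetilde Y''$ to $Y''$, and sends the vertices outside the image of
the injection to zero.

Let $Z''$ be a vertex of $\widetilde X''$ with $|\nu|=j$, and let
$l\leq k-j$. If $\pi Z''\neq0$, then the definition of a mirror gives
$$N_l(Z'',\widetilde Y'')\simeq N_l(\pi Z'',Y'')^\flat$$
for every vertex $Y''$ of $X''$, and every composition factor of
$T^l(\pi Z'')$ is such a vertex. If $\pi Z''=0$, then $\pi$ annihilates
all the composition factors of $T^lZ''$. In both cases, Lemma
\ref{shap} gives, for every simple $Z'\in\cC(K')$,
\begin{equation}\label{transfer}
\begin{split}
(1\otimes\pi)[M_l^+(Z'\boxtimes Z'')]&=[M^-_l(Z'\boxtimes\pi Z'')],\\
(1\otimes\pi)[L_l^+(Z'\boxtimes Z'')]&=[L^-_l(Z'\boxtimes\pi Z'')].
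\end{split}
\end{equation}
By Lemma \ref{jordan}, for $j<k$ the vector $f_iZ''$ lies in the span
of the vertices, and $\pi f_iZ''=f_{-i}\pi Z''$. By \eqref{subst}, it
follows that $(1\otimes\pi)\Theta_l^+=\Theta^-_l(1\otimes\pi)$ on
$Z'\boxtimes Z''$. The map $1\otimes\pi$ sends basis vectors to basis
vectors or to zero, so it commutes with the bar and with
$[\,\cdot\,]_{>0}$. Hence, by \eqref{rec} and induction on $l$,
\begin{equation}\label{transfer2}
(1\otimes\pi)\,\ell_l^+(Z'\boxtimes Z'')=\ell_l^-(Z'\boxtimes\pi Z'').
\end{equation}

Apply $1\otimes\pi$ to the identity \eqref{evenformula} for
$X'\boxtimes\widetilde X''$. By \eqref{transfer} and \eqref{transfer2},
we obtain \eqref{superformula}. In the same way, the
$\psi^+$-invariance of $\ell^+(X'\boxtimes\widetilde X'')$ gives the
$\psi^-$-invariance of $\ell^-(X)$ up to depth $k$. Since $k$ is
arbitrary, this proves (1).

By (1), the class of each $L^-(X)$ is $\sum_Y\ell^-_{YX}(1)[M^-(Y)]$
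after restriction to $\g_0$. The restrictions of the simple modules are
unitriangular with respect to the depth, so inverting the matrix gives
$[M^-(X):L^-(Y)]=d^-_{YX}(1)$. Finally, apply $1\otimes\pi$ to the
expansion of $X'\boxtimes\widetilde X''$ in canonical elements. By
\eqref{transfer2}, for $Y$ of depth at most $k$, the polynomial
$d^-_{YX}$ vanishes unless $Y''$ is a vertex of $X''$, and in that case
it equals
$d^+_{Y'\boxtimes\widetilde Y'',\,X'\boxtimes\widetilde X''}$. Now (2)
and (3) follow from Proposition \ref{even}. \qed\vskip 3mm

Summing \eqref{superformula} over $k$ gives \eqref{intro}. Since
$L_k^-(X)=0$ for $k>mn$, we obtain a finite formula.

\begin{cor}
Let $L^-(X)$ be an irreducible Harish-Chandra module of one of the
supergroups \eqref{forms}. Then its distribution character on the even
subgroup is
$${\rm ch}\,L^-(X)=\sum_{j+l\leq mn}{\rm ch}\,\Lambda^l(V^*\otimes W)
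\cdot{\rm ch}\bigl(\ell^-_j(X)|_{v=1}\bigr).$$
It is determined by $mn$ steps of the recursion \eqref{rec}, together
with the KLV algorithm for the two factors of the even subgroup. \qed
\end{cor}

\subsection{Examples}
\begin{ex}{\rm
Suppose that $K'=GL(V)$ and $K''=GL(W)$. Then every $H_i$ acts by
$-v^{-1}$ on the Lusztig-Vogan modules. So $\E(K')$ and $\E(K'')$ are
the $m$th and $n$th quantum exterior powers of the integral part of
$\V$. The substitution \eqref{subst} with $\epsilon=-$ replaces the
natural module in the second factor by its dual. Thus Theorem
\ref{main} gives Brundan's description of the finite dimensional
irreducible characters \cite{Br}.}
\end{ex}

\begin{ex}{\rm
Consider $GL(2|2,\mathbb{R})$. For integers $a\leq b$, let $D_{a,b}$ be
the module of $GL(2,\mathbb{R})$ with infinitesimal character $\{a,b\}$
attached to the closed $O(2)$-orbit on $\mathbb{P}^1$. It is a discrete
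series for $a<b$, and a limit of discrete series for $a=b$. Put
$D=D_{-1,0}$, and let $F$ be the sum of the trivial and the sign
characters. By \eqref{wgraph},
$$e_{-1}D_{0,0}=f_{-1}D_{-1,-1}=[2]D+F.$$
For $X=D_{0,0}\boxtimes D_{-1,-1}$, the recursion \eqref{rec} gives
$$\ell_1^-(X)=-(v+v^3)\,D\boxtimes D
-v^2(D\boxtimes F+F\boxtimes D)-v\,F\boxtimes F .$$
Hence the Kac module of $X$ has ten composition factors of depth one.
The module $L^-(D\boxtimes D)$ occurs twice, whereas finite dimensional
Kac modules are multiplicity-free.}
\end{ex}

\end{document}
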